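# Non-dicritical foliations on projective spaces are defined by closed forms, up to a cyclic cover

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every non-dicritical codimension one foliation on $\mathbb P^n$, $n\ge3$, has an invariant algebraic hypersurface and is defined by a closed rational 1-form on a cyclic cover. We show that the cover can be necessary, and that its degree is unbounded.

## 1. Introduction

We work over $\mathbb C$. A *foliation* $\mathcal F$ on a projective manifold $X$ is given by an integrable form $\omega\in H^0(X,\Omega^1_X\otimes N_{\mathcal F})$ whose zero set $\operatorname{Sing}\mathcal F$ has codimension at least two.

The foliation is *dicritical* if, near some point, a sequence of blow-ups with smooth centres tangent to the foliation produces a non-invariant exceptional divisor. Equivalently, there is a holomorphic germ $\varphi:(\mathbb C^2,0)\to X$ with
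$$\varphi^*\omega=g(x,y)\,dx,\qquad g\not\equiv0,\qquad g(x,0)\equiv0. \tag{1.1}$$
See [CM, §2.1] and [CCo, §3.1] for these definitions. Simple singularities are non-dicritical. So are all germs with a holomorphic first integral, whatever their multiplicity.

We call $\mathcal F$ *virtually closed* if $g^{1/m}\omega_0$ is closed for some rational 1-form $\omega_0$ defining $\mathcal F$, some rational function $g\neq0$ and some $m\ge1$. Such a foliation is transversely affine, hence transversely projective.

### Previous results

Cerveau [Ce1] proved that a foliation on $\mathbb P^3$ whose non-isolated singularities are all simple is defined by a closed rational 1-form. His motivation was two conjectures about foliations on $\mathbb P^n$, $n\ge3$, that are not rational pull-backs from a surface. Brunella conjectured that they have an invariant algebraic hypersurface. The stronger conjecture of [CLLPT] says that they are transversely projective.

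The best results I know for non-dicritical foliations are due to Pereira [Pe].

* For $n\ge4$, there is an invariant hypersurface.
* For $n\geq 4$, the foliation is logarithmic if the reduction of a general plane section has no saddle-nodes.
* For $n=3$, the first statement holds if some singular curve lies on at least two convergent semi-local separatrices. The second holds if every singular curve does.

Cerveau [Ce2] obtained a logarithmic form assuming an invariant hypersurface of degree $\deg\mathcal F+2$. Cerveau and Lins Neto [CLN] treated the different hypothesis that $\omega$ has nonzero 1-jet everywhere.

### New results

We remove the restrictions on dimension, separatrices and saddle-nodes. Recall that a plane singularity is of *second type* if no saddle-node in its reduction has its weak separatrix in the exceptional divisor. This does not depend on the chosen reduction.

**Theorem A.** *Let $\mathcal F$ be a non-dicritical foliation of degree $d$ on $\mathbb P^n$, $n\ge3$, defined by a homogeneous form $\omega$.*

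1. *The irreducible invariant hypersurfaces $\{F_1=0\},\dots,\{F_k=0\}$ are finite in number, and $k\geq1$. There are rational numbers $\mu_i\ge1$ with $\sum\mu_i\deg F_i=d+2$ such that*
$$d\left(\frac{\omega}{F_1^{\mu_1}\cdots F_k^{\mu_k}}\right)=0 .$$
2. *If a general plane section of $\mathcal F$ has only singularities of second type, then every $\mu_i$ equals $1$. Hence $\mathcal F$ is logarithmic: it is defined by a form $\sum\lambda_i\,dF_i/F_i$.*

Thus both conjectures hold for all non-dicritical foliations. We do not address the dicritical case. Part 2 sharpens Cerveau's conclusion even under his own hypothesis.

**Corollary.** *A foliation on $\mathbb P^3$ is logarithmic if its non-isolated singularities are simple, or if it has canonical singularities.*

The method applies beyond projective space.

**Theorem B.** *A non-dicritical foliation on a projective manifold $X$ of dimension at least three is virtually closed in each of the following cases:*

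1. *some effective ample divisor has invariant support;*
2. *$X$ has Picard number one and $N_{\mathcal F}$ is not numerically trivial.*

**Theorem C.** *Let $\mathcal F$ be a non-dicritical foliation on a smooth projective threefold, with $N_{\mathcal F}$ nef. Every irreducible curve $Z_0\subset\operatorname{Sing}\mathcal F$ with $N_{\mathcal F}\cdot Z_0>0$ lies in an invariant algebraic surface.*

Finally, the fractional exponents in Theorem A cannot be avoided.

**Theorem D.** *For every $n\ge3$ and every prime $m>n$, there is a non-dicritical foliation on $\mathbb P^n$ that is not defined by any closed rational 1-form. Its exponents $\mu_i$ have least common denominator $m$.*

Sections 2 and 3 algebraize formal separatrices. Section 4 proves closedness, using the dual complex of the invariant divisor to control saddle-nodes. Sections 5 and 6 deduce Theorems A and B and prove Theorem D.

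## 2. Formal separatrices

In Sections 2 and 3, $X$ is a smooth projective threefold, $\mathcal F$ is non-dicritical, and $B$ is a finite, possibly empty, union of invariant surfaces.

We apply embedded resolution to $B$, and then the reduction of singularities of Cano–Cerveau and Cano [CC, Ca]. This gives a composition $\pi:Y\to X$ of blow-ups with smooth invariant centres such that $E=\pi^{-1}(B)\cup\operatorname{Exc}(\pi)$ has simple normal crossings and $\mathcal G=\pi^*\mathcal F$ has simple singularities adapted to $E$. Since $\mathcal F$ is non-dicritical, $E$ is invariant.

We use the following consequences of the normal forms of simple singularities. At each $q\in Y$ there are formal coordinates and an integer $\tau\in\{1,2,3\}$ such that $\mathcal G$ is defined by
$$x_1\cdots x_\tau\sum_{i\le\tau}a_i\frac{dx_i}{x_i},\qquad a_i\in\mathbb C[[x_1,\dots,x_\tau]],\qquad\text{some }a_i(0)\ne0. \tag{2.1}$$
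Moreover:

* $E=\{x_1\cdots x_e=0\}$ with $e\in\{\tau-1,\tau\}$;
* $\operatorname{Sing}\mathcal G$ is the union of the axes $x_i=x_j=0$ with $i<j\le\tau$;
* if $\tau=2$, then $k_1a_1(0)+k_2a_2(0)\ne0$ for all positive integers $k_1,k_2$.

When $\tau=2$ and $a_i(0)=0$, the singularity is a saddle-node. The branch $x_i=0$ is then called *weak*, and the other branch *strong*.

Call $q$ a *trace point* if $e=\tau-1\ge1$, and put $T_q=\{x_\tau=0\}$. The trace points fill the *trace curves*, which are the components $Z$ of $\operatorname{Sing}\mathcal G$ that lie in exactly one component $E_Z$ of $E$. These curves are smooth and projective. Fix a connected component $\Gamma$ of their union.

The following gluing goes back to [CC]. We prove the algebraic form that we need.

**Lemma 2.1.** *The $T_q$, $q\in\Gamma$, are the completions of a smooth formal surface $T$ contained in the completion of $Y$ along $\Gamma$.*

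*Proof.* Let $q$ lie on a trace curve $Z$. Choose algebraic local parameters $x,y,z$ at $q$ with $E_Z=\{x=0\}$ and $Z=\{x=y=0\}$. Then $T_q$ is a graph $y=\phi=\sum_{k\ge1}\phi_k(z)x^k$.

Write an algebraic local generator of $\mathcal G$ as $f\,dx+xg\,dy+xh\,dz$. Expand $f$ and $g$ in $x,y$, with coefficients $f_{ij},g_{ij}\in\mathcal O_{Z,q}$. Invariance gives $f(x,\phi,z)+xg(x,\phi,z)\,\partial_x\phi=0$, and hence
$$(f_{01}+kg_{00})\,\phi_k=\text{a polynomial in }\phi_1,\dots,\phi_{k-1}\text{ over }\mathcal O_{Z,q}.$$
The factor $f_{01}+kg_{00}$ is nonzero, by the non-resonance condition at a general point of $Z$. Therefore $\phi_k\in\mathbb C(Z)\cap\mathbb C[[z]]=\mathcal O_{Z,q}$.

The same recursion shows that $y=\phi$ is the only smooth invariant divisor transverse to $E_Z$ in the spectrum of $\widehat{\mathcal O}_{Y,Z}=\mathbb C(Z)[[x,y]]$. So this divisor does not depend on $q$.

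For each $N$, the primary ideals $(y-\phi,x^N)$ are thus algebraic and agree at the generic point of $Z$. They define a subscheme $Z_N\subset Y$. The union $\Gamma_N=\bigcup_{Z\subset\Gamma}Z_N$ has completed ideal $(x_\tau,(x_1\cdots x_{\tau-1})^N)$ at each $q\in\Gamma$. Take $T=\varinjlim\Gamma_N$. ∎

The curve $\Gamma=E\cap T$ is a normal crossing divisor on $T$. Let $I$ be the matrix of the numbers $(Z'\cdot Z)_T=\deg\mathcal O_T(Z')|_Z$, for components $Z,Z'$ of $\Gamma$. It is symmetric, its off-diagonal entries are nonnegative, and its graph is connected. By Perron–Frobenius, its largest eigenvalue has an eigenvector with positive entries.

The next lemma uses the counting argument of Hartshorne and Bost [Ha, Bo].

**Lemma 2.2.** *If $I$ is not negative semidefinite, then $\Gamma$ lies in an irreducible invariant algebraic surface not contained in $E$.*

*Proof.* Approximating the positive eigenvector, we find an effective divisor $C$ on $T$ with support $\Gamma$ such that $(C\cdot Z)_T\ge1$ for all $Z\subset\Gamma$.

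Refine the filtration by the ideals $\mathcal O_T(-jC)$, $j\ge0$, by adding one component at a time. For each $j$ this gives a fixed number of graded pieces, each a line bundle on some $Z$.

Let $H$ be an ample line bundle on $Y$. After twisting by $H^k$, these pieces have degree at most $c(k+1)-j$, with $c$ constant. Their spaces of sections therefore have total dimension $O(k^2)$. Since $h^0(Y,H^k)$ grows like $k^3$, some nonzero section vanishes on $T$.

As $T$ is smooth and connected, its Zariski closure is an irreducible surface. This surface is invariant and not contained in $E$, because the same is true of $T_q$. ∎

Put $M=\pi^*N_{\mathcal F}$. For a component $E_i$ of $E$, put $\nu_i=1+\operatorname{ord}_{E_i}\pi^*\omega$, so that $\nu_i\geq 1$. We need a version on $T$ of the variation formula of Khanedani–Suwa [KS].

**Lemma 2.3.** *There are complex numbers $v_Z$ such that*
$$M\cdot Z=\sum_{Z'\subset\Gamma}v_{Z'}\,(Z'\cdot Z)_T\qquad\text{for all }Z\subset\Gamma .$$
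*If $E_Z=E_i$ and $a_2(0)\ne0$ in (2.1) at a general point of $Z$, then $v_Z=\nu_i-a_1(0)/a_2(0)$.*

*Proof.* Let $\omega_\alpha$ be local expressions of $\pi^*\omega$. Then $\omega_\alpha=g_{\alpha\beta}\omega_\beta$, where $(g_{\alpha\beta})$ is a cocycle for $M$. If $t$ is a local equation of $T$, write $\omega_\alpha=b\,dt+t\gamma$ and set
$$\eta_\alpha=\Big(\frac{db}{b}-\frac{\gamma}{b}\Big)\Big|_T .$$
This form has poles only on $\Gamma$. It is characterized by $d\omega_\alpha=\eta_\alpha\wedge\omega_\alpha$ along $T$, so $\eta_\alpha-\eta_\beta=d\log g_{\alpha\beta}$. Reducing $\omega_\alpha\wedge d\omega_\alpha=0$ modulo $t^2$ gives $d(\gamma/b)=0$ on $T$. Hence $\eta_\alpha$ is closed, and its residue $v_Z$ along each $Z$ is a constant independent of $\alpha$.

Pass to a fine analytic cover of $\Gamma$, and let $x_{Z,\alpha}$ be local equations of the curves $Z$ in $T$. Termwise integration gives
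$$\eta_\alpha=\sum_Z v_Z\,d\log x_{Z,\alpha}+dh_\alpha$$
with $h_\alpha$ formal meromorphic. Thus
$$d\log g_{\alpha\beta}-\sum_{Z'}v_{Z'}\,d\log\frac{x_{Z',\alpha}}{x_{Z',\beta}}=d(h_\alpha-h_\beta).$$
The left side is regular, so $h_\alpha-h_\beta$ is regular. Restrict this identity to $Z$. The map $d:H^1(Z,\mathcal O_Z)\to H^1(Z,\Omega^1_Z)$ is zero, so taking degrees gives the formula.

For the last assertion, compute the residue of $\eta_\alpha$ for the form $x_1^{\nu_i}x_2(a_1dx_1/x_1+a_2dx_2/x_2)$, with $t=x_2$. ∎

## 3. Invariant surfaces

The following lemma adds a sign condition to the separatrix theorem of Camacho–Sad [CS]. Cutting the resolution tree at the saddle-nodes is a device from Toma's proof of that theorem [To].

**Lemma 3.1.** *Let $Z_0\not\subset B$ be a curve that is the image of an exceptional divisor of $\pi$. Then some trace curve $Z$ with $\pi(Z)=Z_0$ satisfies $\operatorname{Re}v_Z\ge0$.*

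*Proof.* Take a general very ample surface $H\subset X$ and a point $p\in H\cap Z_0$. The smooth surface $S=\pi^{-1}(H)$ is transverse to $E$ and to $\operatorname{Sing}\mathcal G$, and it avoids the points with $\tau=3$. The fibre of $S\to H$ over $p$ is a negative definite tree of curves $e_i$. Every trace curve that meets this fibre dominates $Z_0$.

To the dual graph of the fibre, add one vertex for the formal curve $T_q\cap S$ at each trace point $q$ of the fibre. Call the resulting tree $\Theta$. Give $e_i$ the weight $\nu_i$ of the component of $E$ containing it, and give each added vertex the weight $1$. At the point corresponding to an edge $ij$, we have
$$\pi^*\omega|_S=x^{\nu_i}y^{\nu_j}\Big(a_i\frac{dx}x+a_j\frac{dy}y\Big).$$

Orient the saddle-node edges from weak to strong, and delete them. Since $\Theta$ is a tree, some remaining connected component $\Theta_0$ has no outgoing edge. If $\Theta_0$ is a single added vertex, Lemma 2.3 gives $v_Z=\nu_i>0$ for its trace curve, and we are done.

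Otherwise, choose nonzero numbers $\rho_i$, $i\in\Theta_0$, with $\rho_j/\rho_i=a_j(0)/a_i(0)$ along the edges of $\Theta_0$. Put $\rho_j=0$ outside $\Theta_0$. For every compact curve $e_i$ in $\Theta_0$,
$$-\rho_i\,e_i^2=\sum_{j\sim i}\rho_j,\qquad-\nu_i\,e_i^2=\sum_{j\sim i}\nu_j, \tag{3.1}$$
where $j$ runs over the neighbours of $i$ in $\Theta$. The first identity is the Camacho–Sad formula. For the second, the residue of $x^{-\nu_i}\pi^*\omega$ along $e_i$ is a section of $M(-\nu_ie_i)|_{e_i}$, a bundle of degree $-\nu_ie_i^2$. Since $e_i$ is nowhere weak, this section vanishes to order exactly $\nu_j$ at the point $ij$, and nowhere else.

By (3.1), the value of $u_i=\rho_i/\nu_i$ at each compact vertex of $\Theta_0$ is a mean, with positive weights, of its values at the neighbours.

Suppose that $\max_\Theta|u|$, which is positive, is not attained at an added vertex. Then the set where it is attained is stable under passing to neighbours, so it is all of $\Theta$. In that case there are no added vertices and $\Theta=\Theta_0$. By (3.1), $\sum\nu_ie_i$ is orthogonal to every $e_i$, contradicting negative definiteness.

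So the maximum is attained at an added vertex $t\in\Theta_0$. Its neighbour $i$ lies in $\Theta_0$, and $|\rho_i/\rho_t|\le\nu_i$. Hence $\operatorname{Re}v_Z=\nu_i-\operatorname{Re}(\rho_i/\rho_t)\ge0$. ∎

**Proof of Theorem C.** Take $B=\emptyset$. Since $\operatorname{Sing}\mathcal G\subset E$, the curve $Z_0$ is the image of an exceptional divisor. Choose $Z$ as in Lemma 3.1, and let $\Gamma$ be the connected component containing it. By Lemma 2.2, it suffices to show that $I$ is not negative semidefinite. Suppose that it is.

By Lemma 2.3, the vector $I(\operatorname{Re}v)=(M\cdot Z')_{Z'}$ has nonnegative entries, and its $Z$-entry is positive. If $I$ were singular, its kernel would contain a vector with positive entries. That vector would be orthogonal to $I(\operatorname{Re}v)$, which is impossible.

So $I$ is negative definite. Since its off-diagonal entries are nonnegative and its graph is connected, all entries of $-I^{-1}$ are positive. Hence $\operatorname{Re}v_Z<0$, a contradiction. ∎

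**Proposition 3.2.** *Suppose that $\mathcal F$ has finitely many invariant surfaces, and that their union $B$ contains the support of an effective ample divisor. Then there is a composition of blow-ups $\pi:Y\to X$ such that:*

* *$D=\pi^{-1}(B)$ has simple normal crossings and is the support of an effective ample divisor;*
* *every point of $D$ is as in (2.1), with $e=\tau$.*

*Proof.* Start with the reduction of Section 2. Choose an effective ample divisor $B_0$ with support $B$, and an effective exceptional divisor $E'$ such that $-E'$ is $\pi$-ample.

Suppose that some $\Gamma$ meets $D$. Every invariant surface of $Y$ lies in $E$, so $I$ is negative semidefinite by Lemma 2.2. The divisor $C=\pi^*B_0|_T=\sum c_ZZ$ is effective and nonzero, and it has nonnegative degree on each $Z\subset\Gamma$. Hence $C$ lies in the kernel of $I$, and so $\pi$ contracts $\Gamma$. But then
$$0=(E'|_T\cdot C)_T=\sum c_Z\,E'\cdot Z<0 .$$
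So $D$ contains no trace point.

Every curve of $X$ meets $B$. By Lemma 3.1, no exceptional divisor can therefore map onto a curve not contained in $B$. The exceptional divisors not contained in $D$ thus lie over finitely many points of $X\setminus B$. Omit the blow-ups over those points, and choose $E'$ anew. For $k\gg0$, the divisor $k\pi^*B_0-E'$ is ample and effective, with support $D$. ∎

## 4. Closedness

In this section $Y$ is any smooth projective threefold.

**Theorem 4.1.** *Let $D=\sum D_i$ be a simple normal crossing divisor on $Y$ that is the support of an effective ample divisor $A$. Let $L$ be a line bundle, and let $\omega\in H^0(Y,\Omega^1_Y(\log D)\otimes L)$ be integrable, with residues $s_i\in H^0(D_i,L|_{D_i})$. Assume:*

$(*)$ *at each point of $D$, at least one of the residues is nonzero.*

*Then there are an effective $\mathbb Q$-divisor $R=\sum r_iD_i$, an integer $m\ge1$ and a section $\sigma\in H^0(Y,L^m)$ with divisor $mR$ such that $\sigma^{-1/m}\omega$ is closed. Moreover, $R$ is nef and $R^2\equiv0$.*

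Without saddle-nodes one finds $L\equiv0$, as in the computations on surfaces in [Br, Pe]. The main work is to identify $L$ when saddle-nodes are present.

### Step 1. Consequences of ampleness

The variety $Y\setminus D$ is affine, so its cohomology vanishes above degree three. Deligne's degeneration theorem [De] and Serre duality give
$$H^q\big(Y,\Omega^p_Y(\log D)(-D)\big)=0\qquad\text{for }p+q<3. \tag{4.1}$$
Let $Z$ run over the irreducible double curves of $D$. There is a standard exact sequence
$$0\to\Omega^1_Y(\log D)(-D)\to\Omega^1_Y\to\bigoplus_i\Omega^1_{D_i}\to\bigoplus_Z\Omega^1_Z\to0 .$$
Together with (4.1), it gives:

**(a)** Holomorphic 1-forms on the $D_i$ that agree on the double curves come from a unique holomorphic 1-form on $Y$.

Let $\Delta$ be the dual complex of $D$. It is connected, since $A$ is ample. By the Mayer–Vietoris spectral sequence, $H^1(\Delta,\mathbb C)$ is the kernel of $H^1(\mathcal O_D)\to\bigoplus H^1(\mathcal O_{D_i})$. The map $H^1(\mathcal O_Y)\to H^1(\mathcal O_D)$ is onto by (4.1). The map $H^1(\mathcal O_Y)\to\bigoplus H^1(\mathcal O_{D_i})$ is injective by (a) and Hodge symmetry. Hence:

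**(b)** $H^1(\Delta,\mathbb R)=0$.

### Step 2. Local structure of the residues

In a local frame of $L$, and in coordinates with $D\subset\{xyz=0\}$, write $\omega$ as
$$w=a\frac{dx}x+b\frac{dy}y+c\frac{dz}z .$$
Put $\delta_1=x\partial_x$, $\delta_2=y\partial_y$ and $\delta_3=z\partial_z$. Integrability reads
$$a(\delta_2c-\delta_3b)+b(\delta_3a-\delta_1c)+c(\delta_1b-\delta_2a)=0. \tag{4.2}$$
On $x=y=0$ this gives $b\,\delta_3a=a\,\delta_3b$. So $[s_i:s_j]$ is constant along each double curve $Z\subset D_i\cap D_j$. It is defined generically by $(*)$.

Call $Z$ *balanced* if neither residue vanishes identically on it. Otherwise exactly one does, say $s_i$. We then call $Z$ a *saddle-node curve*, with *weak* component $D_i$, *strong* component $D_j$ and *order* $k_Z=\operatorname{ord}_Zs_i$. By $(*)$, the divisor of $s_i$ is
$$W_i=\sum k_ZZ,$$
where the sum is over the curves along which $D_i$ is weak.

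At a triple point we may assume $a=1$. Write
$$c|_{z=0}=x^ky^l\cdot\text{unit},\qquad b|_{y=0}=x^{k'}z^{l'}\cdot\text{unit}.$$
Restrict (4.2) to $z=0$, divide by $c$ and evaluate at the origin. This gives $l=b(0)k$. Symmetrically, $l'=c(0)k'$.

Denote the three components by $D_x,D_y,D_z$. Up to exchanging $y$ and $z$, there are three cases.

* **(I)** $k=k'=0$. All three residues are nonzero at the point, and all three curves are balanced.
* **(II)** $k>0=k'$. The component $D_z$ is weak along its intersections with $D_x$ and $D_y$, with orders $k$ and $l$. The curve $D_x\cap D_y$ is balanced, with $s_y/s_x=l/k$.
* **(III)** $k,k'>0$. Then $l=l'=0$. The components $D_y$ and $D_z$ are weak along their intersections with $D_x$. The curve $D_y\cap D_z$ is balanced, and constancy of $b/c$ on it gives $k=k'$.

In particular, the strong residue vanishes nowhere on a saddle-node curve $Z$, so $L\cdot Z=0$. Hence $L^2\cdot D_i=L\cdot W_i=0$ for every $i$, and
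$$L^2\cdot A=0. \tag{4.3}$$
Also $L\cdot A\cdot D_i=A\cdot W_i\geq0$. So $L\cdot A^2\ge0$, with equality exactly when there is no saddle-node curve.

### Step 3. The numerical class of $L$

**Claim.** *There is an effective nef $\mathbb Q$-divisor $R=\sum r_iD_i$ with $R\equiv L$, whose support $P$ has the following properties.*

1. *If $D_i\not\subset P$, then $R|_{D_i}=W_i$ as divisors.*
2. *If $D_i\subset P$, then $s_i$ vanishes nowhere, $R|_{D_i}\equiv0$, and $s_j/s_i=r_j/r_i$ on every double curve in $D_i\cap D_j$.*

If there is no saddle-node curve, then $L\cdot A^2=L^2\cdot A=0$. The Hodge index theorem gives $L\equiv0$, and we take $R=0$. Assume from now on that saddle-node curves exist.

*Heights.* Assign the value $1$ to each saddle-node edge of $\Delta$, oriented from weak to strong, and $0$ to each balanced edge. By (I)–(III), this is a cocycle. By (b), it is the coboundary of a function on the vertices, which we call the *height*.

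Let $P$ be the union of the components of maximal height. They are nowhere weak, so their residues trivialize $L$ on them. Edges inside $P$ are balanced. Edges joining $P$ to its complement are saddle-node edges with strong end in $P$.

*Coefficients.* Define a cochain with values in $\mathbb R_{>0}$ by giving an oriented edge $Z$ from $i$ to $j$ the value

* $|s_j/s_i|$, if both ends are in $P$;
* $k_Z$, if only $j$ is in $P$;
* $1$, if neither end is in $P$.

Cases (I)–(III) show that this is a multiplicative cocycle. By (b), it equals $t_j/t_i$ for some positive numbers $t_i$. Put $R=\sum_{D_i\subset P}t_iD_i$.

Let $D_i=\{x=0\}$ lie in $P$. For each double curve $Z\subset D_i\cap D_j$, put $\lambda_Z=s_j/s_i$. The local forms $(w/a-dx/x)|_{D_i}$ define a logarithmic connection on the normal bundle of $D_i$. Its residues give the Camacho–Sad relation $D_i|_{D_i}=-\sum\lambda_ZZ$ in $H^2(D_i,\mathbb C)$. Therefore
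$$R|_{D_i}=t_i\sum_Z\big(|\lambda_Z|-\lambda_Z\big)Z\quad\text{in }H^2(D_i,\mathbb C). \tag{4.4}$$
Intersecting with $A$ and taking real parts, we get $R^2\cdot A\ge0$.

On the other hand, $R\cdot L\cdot A=0$, because $L$ is trivial on the components of $P$. By (4.3), the class $L\not\equiv0$ is isotropic for the form $(\xi,\xi')\mapsto A\cdot\xi\cdot\xi'$. The Hodge index theorem now forces
$$R\equiv cL\ \text{ with }c>0,\qquad R^2\cdot A=0 .$$
So $\lambda_Z=|\lambda_Z|$ throughout (4.4), and $R|_{D_i}\equiv0$ for $D_i\subset P$. This proves property 2 and shows that $R$ is nef.

*Every strong component lies in $P$.* If $W_i\ne0$, then $R|_{D_i}\equiv cW_i\not\equiv0$. So $D_i$ meets $P$ without being contained in it, and its height is one less than the maximum. The strong components along $W_i$ therefore lie in $P$.

*The divisor $D-P$ is connected.* Each of its connected components meets $P$, because $D$ is connected. Suppose that there are two of them, and let $A'$ and $A''$ be the parts of $A$ that they support. Since $R$ is numerically trivial on $P$,
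$$R\cdot A'^2=R\cdot A\cdot A'>0,\qquad R\cdot A''^2=R\cdot A\cdot A''>0,\qquad R\cdot A'\cdot A''=0 .$$
But $R$ is a limit of ample classes, so the form $R\cdot\xi\cdot\xi'$ has at most one positive eigenvalue. This is a contradiction.

*Normalization.* The numbers $t_i$ are therefore all equal outside $P$. Rescale them to be $1$ there. Then $t_j=k_Z$ whenever $D_j$ is strong along $Z$. This proves property 1, and also $c=1$.

On each connected component of $P$, the positive vector $(t_j)$ spans the kernel of the integer matrix $(A\cdot D_j\cdot D_k)$, by Perron–Frobenius. One of its entries is an integer $k_Z$, so all its entries are rational. The claim is proved.

### Step 4. A flat connection for which $\omega$ is closed

Choose $m$ such that $mR$ is integral. The numerically trivial line bundle $L^m(-mR)$ has a flat holomorphic connection. This induces a flat logarithmic connection $\nabla$ on $L$, with local connection forms
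$$\gamma=-\sum r_i\frac{dx_i}{x_i}+(\text{a closed holomorphic form}).$$

By $(*)$, the zero set of $\omega$ as a logarithmic form is disjoint from $D$, so it is finite. Let $Y^\circ$ be its complement. On $Y^\circ$ the sheaf $\mathcal Q=\Omega^1_Y(\log D)/L^{-1}$ is locally free.

Integrability gives locally $dw=\beta\wedge w$, with $\beta$ logarithmic. Hence
$$\nabla\omega=\theta\wedge\omega$$
for a unique $\theta\in H^0(Y^\circ,\mathcal Q)$, represented locally by $\beta+\gamma$. We shall modify $\nabla$ so that $\theta=0$.

At a general point of $D_i=\{x=0\}$, choose a representative of $\theta$ with zero residue along $D_i$. Its pull-back to $D_i$ is a well-defined 1-form $\alpha_i$. To compute it, write
$$w=a\frac{dx}x+w',\qquad\beta=\beta_0\frac{dx}x+\beta',\qquad\gamma=-r_i\frac{dx}x+\gamma',$$
where the primed forms have no pole along $D_i$. The residue of $dw=\beta\wedge w$ gives $da=a\beta'-\beta_0w'$ on $D_i$. Subtracting $(\beta_0-r_i)w/a$ from $\beta+\gamma$, we obtain
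$$\alpha_i=\Big(\frac{da}a+\gamma'+r_i\frac{w'}a\Big)\Big|_{D_i}. \tag{4.5}$$

By the claim, $\alpha_i$ has at most logarithmic poles along the double curves. Its residue along $Z\subset D_i\cap D_j$ is

* $\operatorname{ord}_Zs_i-r_j=0$, if $D_i\not\subset P$;
* $-r_j+r_is_j/s_i=0$, if $D_i\subset P$.

So $\alpha_i$ is holomorphic.

The forms $\alpha_i$ agree on the double curves. Indeed, near a general point of $Z=\{x=y=0\}$ we may assume $a\ne0$. There is then a vector field $v=\partial_z+fx\partial_x$ with $w(v)=0$. It is tangent to both components and spans $T_Z$. The holomorphic function $\theta(v)$ restricts to $\alpha_i(v)$ on $D_i$ and to $\alpha_j(v)$ on $D_j$.

By (a), the $\alpha_i$ come from a holomorphic 1-form $\alpha$ on $Y$, which is necessarily closed. Replace $\nabla$ by the flat connection $\nabla-\alpha$. Now every $\alpha_i$ is zero, which means that $\theta\in H^0(Y^\circ,\mathcal Q(-D))$.

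Removing finitely many points from a smooth threefold does not change $H^0$ or $H^1$ of a vector bundle. So there is an exact sequence
$$H^0\big(Y,\Omega^1_Y(\log D)(-D)\big)\to H^0\big(Y^\circ,\mathcal Q(-D)\big)\to H^1\big(Y,L^{-1}(-D)\big).$$
The first group vanishes by (4.1). For small rational $\varepsilon>0$, the $\mathbb Q$-divisor $L+\varepsilon A$ is ample, its fractional part has simple normal crossings, and its round-up is $L+D$. So the last group vanishes by the Kawamata–Viehweg theorem. Thus $\theta=0$, that is, $\nabla\omega=0$.

### Step 5. The monodromy is finite

The connection induced on $L^m(-mR)$ has no poles. Let $\chi:H_1(Y,\mathbb Z)\to\mathbb C^*$ be its monodromy.

For $D_i\not\subset P$, the vanishing of (4.5) says that $s_i$ is flat. So $s_i^m$ gives a flat trivialization of $L^m(-mR)|_{D_i}$, and $\chi$ is trivial on $H_1(D_i,\mathbb Z)$.

We show that these groups generate a subgroup of finite index in $H_1(Y,\mathbb Z)$. By the Hodge decomposition, it suffices to show that a holomorphic 1-form $\xi$ on $Y$ is zero if it pulls back to zero on every $D_i\not\subset P$.

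Let $\kappa$ be the class of $\sqrt{-1}\,\xi\wedge\bar\xi$. Then $\kappa\cdot R\cdot D_i=0$ for every $i$, because $\kappa$ vanishes on the components outside $P$ and $R$ vanishes on those in $P$. Hence
$$0=\kappa\cdot R\cdot A=\sum_i r_i\,\kappa\cdot A\cdot D_i .$$
Every term is nonnegative, so $\xi$ pulls back to zero on the components of $P$ as well. By (a), $\xi=0$.

So $\chi$ has finite order. After replacing $m$ by a multiple, there is a flat section $\sigma$ of $L^m$ with divisor $mR$. The equation $\nabla\omega=0$ says that $\sigma^{-1/m}\omega$ is closed. Finally, $R^2\equiv0$ by property 2 of the claim. This proves Theorem 4.1. ∎

## 5. Proofs of Theorems A and B

**Theorem B in dimension three.** In case 2, the bundle $N_{\mathcal F}^{-1}$ cannot be ample, by Akizuki–Nakano vanishing. So $N_{\mathcal F}$ is ample. The Baum–Bott formula expresses $N_{\mathcal F}^2$ as a combination of the singular curves, so a singular curve exists. Theorem C then gives an invariant surface, which is ample. We are reduced to case 1.

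If there are infinitely many invariant surfaces, then $\mathcal F$ has a rational first integral by the Darboux–Jouanolou theorem [Jo], and we are done.

Otherwise, take the model of Proposition 3.2 and put $L=N_{\mathcal G}(-D)$. The foliation $\mathcal G$ is defined by a section of $\Omega^1_Y(\log D)\otimes L$, which satisfies $(*)$ by (2.1). Theorem 4.1 shows that $\mathcal F$ is virtually closed. We record that the resulting closed form has a pole of order $1+r_i\ge1$ along each invariant surface.

**Theorem B in any dimension.** Let $X_3\subset X$ be a general three-dimensional linear section in a projective embedding. The zeros of $\omega|_{X_3}$ have codimension at least two. The restricted foliation is non-dicritical by (1.1). It inherits hypothesis 1 or 2, the latter by the Lefschetz theorem. So it is defined by a closed form $\Omega$ whose power $\Omega^{\otimes m}$ is rational.

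We extend $\Omega$ by the standard argument. A general linear curve section $C\subset X_3$ avoids the zeros of $\omega|_{X_3}$. Near each point of $C$, choose a first integral $t$ of $\mathcal F$ that is a submersion on $X_3$. On $X_3$ we have $\Omega^{\otimes m}=h(t)\,dt^{\otimes m}$, with $h$ meromorphic.

The same formula defines a local extension to $X$. These extensions glue near $C$, because the changes of first integral on $X$ are determined by their restrictions to $X_3$.

Let $\omega_0$ be a rational form defining $\mathcal F$. Dividing the extension by $\omega_0^{\otimes m}$ gives a meromorphic function $g$ near $C$, and hence, by GAGA, a formal rational function along $C$. By a theorem of Faltings, every formal rational function along a positive-dimensional linear section of $X$ of this kind is rational (see [BDN]; for $\mathbb P^n$ this is the Hironaka–Matsumura theorem used in [Ce1]). So $g$ is rational, and $g^{1/m}\omega_0$ is closed. ∎

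**Proof of Theorem A.** *Part 1.* A rational first integral would have a base point on a general plane, and resolving it would give a map as in (1.1). So there is no rational first integral, and by [Jo] there are finitely many invariant hypersurfaces.

Choose a $\mathbb P^3$ that is general also with respect to these hypersurfaces, and apply the preceding proof. The divisorial zeros and poles of a closed form are invariant. So the closed form obtained is a constant multiple of $\omega/\prod F_i^{\mu_i}$, with $\mu_i\in\mathbb Q$. Homogeneity gives $\sum\mu_i\deg F_i=d+2$, and restriction to $\mathbb P^3$ gives $\mu_i=1+r_i\ge1$.

*Part 2.* We may assume $n=3$. Suppose that $R\ne0$. Let $H$ be a general plane and $S=\pi^{-1}(H)$. Since $R$ is nef and nonzero, and $\pi^*H$ is nef and big, we have $R\cdot(\pi^*H)^2>0$. So $R|_S$ is a nonzero effective divisor of square zero.

It cannot be orthogonal to all exceptional curves of $S\to H$. Otherwise it would be the pull-back of a nonzero effective $\mathbb Q$-divisor on $\mathbb P^2$, and its square would be positive.

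Hence some exceptional curve $e\subset D_i\cap S$ has $L\cdot e=R\cdot e>0$, and so $e$ meets $W_i$. At the intersection point, $e$ is the weak separatrix of a saddle-node of $\mathcal G|_S$. This contradicts the second type hypothesis.

Thus $R=0$. The form $\omega/\prod F_i$ is closed with simple poles on $\mathbb P^n$, so it equals $\sum\lambda_i\,dF_i/F_i$. ∎

**Proof of the Corollary.** Simple singularities are non-dicritical. Isolated singularities in dimension three have holomorphic first integrals [Ma], so they are non-dicritical too. Canonical singularities on a smooth threefold are non-dicritical by [CSp].

In both cases the transversal type along each singular curve is reduced; for the canonical case, see [LPT, §3]. The other singularities of a general plane section are tangencies, which have holomorphic first integrals. All these singularities are of second type, so Theorem A applies. ∎

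## 6. Proof of Theorem D

Let $m>n$ be prime and let $\zeta=e^{2\pi\sqrt{-1}/m}$. Consider the cyclic cover
$$p:V=\{s^m=x_0^m+\dots+x_n^m\}\longrightarrow\mathbb P^n,$$
with deck transformation $\iota:s\mapsto\zeta s$. For $j\in\mathbb Z/m$, put
$$f_j=\sum_{k=0}^n(\zeta^js)^{n-k}x_k^{\,k},$$
and define
$$u=\frac{f_0f_1\cdots f_{m-1}}{s^{mn-1}x_0},\qquad\Omega=du+\sum_j\zeta^{-j}\frac{df_j}{f_j}.$$
Since $\sum\zeta^{-j}=0$, the form $\Omega$ is a closed rational 1-form on $V$. It has poles along all components of $sx_0\prod f_j=0$.

We have $\iota^*f_j=f_{j+1}$ and $\iota^*u=\zeta u$, so $\iota^*\Omega=\zeta\Omega$. Therefore $\Omega$ defines the pull-back of a foliation $\mathcal F$ on $\mathbb P^n$.

**The foliation $\mathcal F$ is non-dicritical.** Suppose that $\varphi$ satisfies (1.1). Its image lies in no invariant hypersurface, since $\varphi^*\omega\neq0$. After moving the base point along $y=0$ and replacing $y$ by $y^m$, we can lift $\varphi$ to a germ $\psi$ with values in $V$.

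The form $\psi^*\Omega$ is nonzero, closed and proportional to $dx$. So
$$\psi^*\Omega=h(x)\,dx,\qquad h\not\equiv0. \tag{6.1}$$

Let $\operatorname{ord}$ denote the order along $y=0$ after pull-back by $\psi$, with homogeneous coordinates normalized so that one of them has order zero. By (6.1), $\psi^*\Omega$ has no pole along $y=0$. Hence
$$\operatorname{ord}u\ge0,\qquad\sum_j\zeta^{-j}\operatorname{ord}f_j=0 .$$
Since $m$ is prime, the second relation forces all the $f_j$ to have the same order $e$. The first then reads
$$me\ge(mn-1)\operatorname{ord}s+\operatorname{ord}x_0. \tag{6.2}$$

The $n+1$ monomials $s^{n-k}x_k^k$ have distinct characters under $\iota$, because $m>n$. Each is therefore a linear combination of the $f_j$, and so
$$e\le(n-k)\operatorname{ord}s+k\operatorname{ord}x_k\qquad(0\le k\le n). \tag{6.3}$$

Suppose that $\operatorname{ord}s>0$. The equation of $V$ then shows that $\operatorname{ord}x_k=0$ for some $k\ge1$. By (6.3), $e\le(n-1)\operatorname{ord}s$, which contradicts (6.2).

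So $\operatorname{ord}s=0$. Then (6.3) with $k=0$ gives $e=0$, and (6.2) gives $\operatorname{ord}x_0=0$.

Consequently, for general $x$, the map $p$ is étale and $\Omega$ is holomorphic at $\psi(x,0)$. There $\Omega$ is a holomorphic multiple of $p^*\omega$. By (1.1), $\psi^*\Omega$ then vanishes along $y=0$, contradicting (6.1).

**No closed rational form defines $\mathcal F$.** Suppose that $\Omega'$ is such a form. Then $\Omega=g\,p^*\Omega'$, where $g$ is a rational function with $dg\wedge\Omega=0$ and $\iota^*g=\zeta g$. So $g^m$ descends to a nonconstant rational first integral of $\mathcal F$. We saw in Section 5 that this is impossible for a non-dicritical foliation on $\mathbb P^n$.

The absence of a rational first integral also shows that the closed form of Theorem A is a constant multiple of $\Omega$. Since $\Omega^{\otimes m}$ descends to $\mathbb P^n$, all the numbers $m\mu_i$ are integers. The $\mu_i$ are not all integers, and $m$ is prime, so their least common denominator is $m$. ∎

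## References

[BDN] P. Bonacini, A. Del Padrone, M. Nesci, *On a theorem of Faltings on formal functions*, arXiv:0810.1688.

[Bo] J.-B. Bost, *Algebraic leaves of algebraic foliations over number fields*, Publ. Math. IHÉS 93 (2001).

[Br] M. Brunella, *Some remarks on indices of holomorphic vector fields*, Publ. Mat. 41 (1997).

[Ca] F. Cano, *Reduction of the singularities of codimension one singular foliations in dimension three*, Ann. of Math. 160 (2004).

[CC] F. Cano, D. Cerveau, *Desingularization of non-dicritical holomorphic foliations and existence of separatrices*, Acta Math. 169 (1992).

[CCo] F. Cano, N. Corral, *Logarithmic models for non-dicritical foliations*, arXiv:2005.11351.

[Ce1] D. Cerveau, *Codimension one holomorphic foliations on $\mathbb P^n_{\mathbb C}$: problems in complex geometry*, arXiv:1201.6165.

[Ce2] D. Cerveau, *Formes logarithmiques et feuilletages non dicritiques*, arXiv:1304.4858.

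[CLLPT] D. Cerveau, A. Lins Neto, F. Loray, J. V. Pereira, F. Touzet, *Complex codimension one singular foliations and Godbillon–Vey sequences*, Mosc. Math. J. 7 (2007).

[CLN] D. Cerveau, A. Lins Neto, *A structural theorem for codimension-one foliations on $\mathbb P^n$, $n\ge3$, with an application to degree-three foliations*, Ann. Sc. Norm. Super. Pisa (5) 12 (2013).

[CM] F. Cano, J.-F. Mattei, *Hypersurfaces intégrales des feuilletages holomorphes*, Ann. Inst. Fourier 42 (1992).

[CS] C. Camacho, P. Sad, *Invariant varieties through singularities of holomorphic vector fields*, Ann. of Math. 115 (1982).

[CSp] P. Cascini, C. Spicer, *MMP for co-rank one foliations on threefolds*, Invent. Math. 225 (2021).

[De] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).

[Ha] R. Hartshorne, *Cohomological dimension of algebraic varieties*, Ann. of Math. 88 (1968).

[Jo] J.-P. Jouanolou, *Hypersurfaces solutions d'une équation de Pfaff analytique*, Math. Ann. 232 (1978).

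[KS] B. Khanedani, T. Suwa, *First variation of holomorphic forms and some applications*, Hokkaido Math. J. 26 (1997).

[LPT] F. Loray, J. V. Pereira, F. Touzet, *Singular foliations with trivial canonical class*, Invent. Math. 213 (2018).

[Ma] B. Malgrange, *Frobenius avec singularités, I. Codimension un*, Publ. Math. IHÉS 46 (1976).

[Pe] J. V. Pereira, *Algebraic separatrices for non-dicritical foliations on projective spaces of dimension at least four*, arXiv:1801.03280.

[To] M. Toma, *A short proof of a theorem of Camacho and Sad*, Enseign. Math. 45 (1999).
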